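\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rmq}[prop]{Remark}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sha}{\mathrm{Sha}}

\begin{document}
\title{Zero-cycles of degree 1 on families of hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Summary}: Assuming the finiteness of Tate--Shafarevich groups, we prove
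the Hasse principle for zero-cycles of degree 1 for a Zariski dense open set
of double covers of $\bP^1\times\bP^n$ branched in bidegree $(2m,2l)$. The
number field is arbitrary, $n\geq 2m+2$, and $l$ is unrestricted. This
includes complete deformation families of simply connected varieties of
general type.

\smallskip

{\em R\'esum\'e}: En admettant la finitude des groupes de Tate--Shafarevich,
on \'etablit le principe de Hasse pour les z\'ero-cycles de degr\'e 1 pour des
familles compl\`etes de vari\'et\'es simplement connexes de type g\'en\'eral,
fibr\'ees en courbes hyperelliptiques.

\bigskip

{\em Keywords}: zero-cycles, Hasse principle, varieties of general type, Prym
varieties, Selmer groups.

MSC 2020. Primary: 14G12, 14C25, 11G35. Secondary: 11G10, 14H40.

\section{Introduction}

Let $k$ be a number field. A conjecture of Colliot-Th\'el\`ene--Sansuc and
Kato--Saito (see \cite{CT99}) predicts that a smooth, projective,
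geometrically connected $k$-variety has a zero-cycle of degree 1 whenever the
Brauer--Manin obstruction allows it. Colliot-Th\'el\`ene \cite{CT08} checked
this for Poonen's threefolds \cite{Po}. He starts from a fibration with one
everywhere locally soluble fibre, and moves to a nearby fibre for which the
Hasse principle is known. For fibrations with rationally connected fibres there
is now a general theory (Wittenberg \cite{Wi}, Harpaz--Wittenberg \cite{HW}).

The conjecture places no restriction on the geometry, but little is known for
varieties which are not uniruled. If Tate--Shafarevich groups are finite, it
holds for curves (Saito \cite{Sa}) and, by Swinnerton-Dyer's method, for many
Kummer varieties \cite{SSD,HS,Mo2}. Under the same assumption,
Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CTSS} have recently treated
surfaces of general type $y^2=f_1(x_1)f_2(x_2)$. These are dominated by products
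of curves, and the $f_i$ are subject to conditions on their Galois groups and on
their reduction at two primes.

In this paper, again {\em assuming the finiteness of Tate--Shafarevich groups},
we prove a fibration theorem whose fibres are hyperelliptic curves of any genus
$\geq 1$ (Theorem \ref{main}). It has the following consequence
(Corollary \ref{hasse}).

\begin{quote}
{\em Let $m\geq2$ and $n\geq 2m+2$. Let $g_0,\dots,g_{2m}\in k[y_0,\dots,y_n]$
be forms of the same even degree $2l>0$ which define a smooth complete
intersection. Then the smooth projective models of the double cover
$$w^2=\sum_{i=0}^{2m}g_i(y)\,x_0^{2m-i}x_1^i$$
of $\bP^1\times\bP^n$ satisfy the Hasse principle for zero-cycles of degree 1.}
\end{quote}

The hypothesis on the $g_i$ is Zariski open, and no arithmetic condition is
imposed. For $m\geq3$ and $l\geq n+2$, the smooth members of this family are
simply connected varieties of general type, and the family contains all their
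small deformations. As far as we know, the conjecture had not been proved for any
such family, even conditionally, except where a zero-cycle of degree 1 exists
for geometric reasons. For $m=2$ and $l=n+1$ one obtains Calabi--Yau varieties.
The conjecture for arbitrary varieties remains open.

Hyperelliptic curves can violate the Hasse principle for zero-cycles of
degree 1, and one does not know how to control the Selmer groups of their
Jacobians when the moduli vary. We therefore move along a fibre of the map from
the base to the space of binary forms. There the curves are quadratic twists of
a single curve $C$, and the twisting function has simple zeros. In this way the
variety receives a map from $C^d\times D^d$ for every $d\in k^*$, where $D$ is a
ramified double cover of a curve of large genus. We then find $d$ for which both
twists have a zero-cycle of degree 1.

This last step is modelled on \cite{CTSS}, where both curves are hyperelliptic.
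Selmer groups are reduced as in Mazur--Rubin \cite{MR} and Harpaz--Skorobogatov
\cite{HS}. Parity is controlled by quadratic forms as in \cite{PR2,KMR,Mo1}, and
is changed at primes of nodal reduction as in \cite{CTSS}. The additional
difficulty is that the Prym variety of $D$ has no natural principal
polarization, and its 2-torsion is a reducible Galois module.

Section 2 describes the varieties and the curves $C$ and $D$. Section 3 computes
their monodromy. Section 4 produces the twist. In Section 5 we pass to an
extension of odd degree, by the argument of \cite{CT08}, and conclude.

\section{The varieties}

Let $B$ be a smooth, projective, geometrically connected $k$-variety with
$H^1(B_{\bar k},\Z/2)=0$, and let $\cL$ be an ample line bundle on $B$. Let
$m\geq2$ and $r\geq1$, and suppose
$$\dim B\geq r+2 .$$
Let $f_0,\dots,f_r\in k[x_0,x_1]$ be linearly independent forms of degree $2m$,
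spanning a linear system $\Lambda\simeq\bP^r$. Let
$g_0,\dots,g_r\in H^0(B,\cL^{\otimes2})$. We assume:

\smallskip

(H1) Over $\bar k$, the system $\Lambda$ contains a pencil without base points
in which every member has at least $2m-1$ distinct roots.

(H2) The scheme $Z\subset B$ defined by $g_0=\dots=g_r=0$ is smooth of pure
codimension $r+1$.

\smallskip

Hypothesis (H1) holds for the complete system, $r=2m$. A pencil as in (H1)
defines a simply branched cover $\bP^1\to\bP^1$, so its monodromy group is
$S_{2m}$.

Let $X\to\bP^1\times B$ be the double cover
$$w^2=F(x,y):=\sum_{i=0}^r f_i(x)g_i(y).$$
For $y\in B$ put $f_y=F(\cdot,y)$. This form depends on a trivialization of $\cL$
at $y$ only through a square factor. Let $U\subset B$ be the open set where $f_y$
has $2m$ distinct roots. Then $X_U\to U$ is a smooth family of curves of genus
$m-1$. Let $B_0\subset B$ be the closed set where $f_y$ is geometrically a square,
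possibly zero. Outside $B_0$ the fibres of $X\to B$ are geometrically integral.

For a nonzero form $f=\sum a_if_i$, let $W_f\subset B$ be defined by
$a_ig_j=a_jg_i$ for all $i,j$. This amounts to $r$ equations. On $W_f$ one has
$g_i=a_it$ for a section $t$ of $\cL^{\otimes2}$ with zero scheme $Z$. Thus
\begin{equation}\label{product}
F(x,y)=f(x)\,t(y)\quad\hbox{on }\bP^1\times W_f .
\end{equation}

\begin{prop}\label{geom}
(i) The set $B_0$ has codimension at least 2 in $B$.

(ii) Each $W_f$ has pure codimension $r$, is smooth along $Z$, and has finitely
many singular points. For general $f$ it is smooth.
\end{prop}

\begin{proof}
By (H2), the map $(g_0,\dots,g_r)$ to affine space, defined locally, is smooth
along $Z$.

The squares form a closed subset of $\Lambda$ which misses a line, by (H1). So
the cone of squares has codimension at least 2, and the same holds for $B_0$ near
$Z$. Every irreducible divisor of $B$ meets $Z$, since it has dimension at least
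$r+1$ and $\cL$ is ample. This proves (i).

Near $Z$ the scheme $W_f$ is smooth of codimension $r$. The closed set where this
fails lies in the affine scheme $W_f\setminus Z$, so it is finite. The last
assertion is generic smoothness for $B\setminus Z\to\Lambda$.
\end{proof}

Put $\nu=\dim B-r-1\geq1$. Fix very ample line bundles $H_1,\dots,H_\nu$ on $B$
such that $\omega_B\otimes H_1\otimes\dots\otimes H_\nu$ is a square and $H_\nu$
is a product of four very ample bundles. For $h=(h_i)\in\prod|H_i|$ put
$$\Gamma=W_f\cap h_1\cap\dots\cap h_\nu .$$
Call $(f,h)$ {\em regular} if $f$ has distinct roots, $\Gamma$ is a smooth curve,
and the zeros $z_1,\dots,z_b$ of $t$ on $\Gamma$ are simple. Regular pairs form a
dense open subset of $\Lambda\times\prod|H_i|$. For such a pair, $\Gamma$ is
geometrically connected by the Lefschetz theorem, and
$b=(2\cL)^{r+1}H_1\cdots H_\nu$ is a positive multiple of 4.

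Let $J_\Gamma$ be the Jacobian of $\Gamma$ and $V=J_\Gamma[2]$. By adjunction,
$\omega_\Gamma$ is the square of a line bundle coming from $B$. This theta
characteristic gives a Galois invariant quadratic form $q:V\to\F_2$ whose
bilinear form is the Weil pairing $\langle\ ,\ \rangle$ (\cite{Mu1}).

Let $\cS$ be the variety of pairs $(y,h)$ with $y\in h_1\cap\dots\cap h_\nu$. It
is a fibre product of projective bundles over $B$. Let $\cS^0$ be the open set
where $y\in U$ and $(f_y,h)$ is regular. To a point of $\cS^0$ we attach the form
$f=f_y$, the curve $\Gamma$ with its rational point $o=y$, and the double covers
$$C:\ w^2=f(x)\quad\hbox{of }\bP^1,\qquad D:\ u^2=t\quad\hbox{of }\Gamma .$$
Since $t(o)=1$, the point $o$ lifts to a rational point of $D$.

For a nonzero scalar $d$, let $C^d$ and $D^d$ be the twists $dw^2=f$ and
$du^2=t$. By (\ref{product}), the formula $(x,w;y',u)\mapsto(x,y',dwu)$ defines
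the top map in the diagram
\begin{equation}\label{diagram}
\begin{array}{ccc}
C^d\times D^d&\to&X\\
\downarrow&&\downarrow\\
\bP^1\times\Gamma&\hookrightarrow&\bP^1\times B .
\end{array}
\end{equation}
The open set $u\neq0$ is mapped into $X_U$.

\section{Their monodromy}

Take a point of $\cS^0$ with residue field $k'$. Let $K/k'$ be the extension
generated by the points of $V$, the $z_i$ and the roots of $f$. Its Galois group is
a subgroup
$$G\subset O(V,q)\times S_b\times S_{2m}.$$
Let $K'/K$ be generated by the halves of the classes $o-z_i$ in $J_\Gamma$.

For $0\neq\delta\in V$ let $\tau_\delta$ be the transvection
$x\mapsto x+\langle x,\delta\rangle\delta$. It preserves $q$ if and only if
$q(\delta)=1$. We say that the point has {\em large monodromy} if:

\smallskip

(M1) $G=G_V\times S_b\times S_{2m}$ for a subgroup $G_V$ of $O(V,q)$.

(M2) $V$ is a nonzero simple module for the normal subgroup $G_0$ generated by the
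transvections in $G_V$.

(M3) The classes $z_i-z_j$ do not all lie in $2J_\Gamma(K)$.

\begin{prop}\label{mono}
The generic point of $\cS$ has large monodromy. Moreover, there are closed points
$s_1,s_2,s_3$ of $\cS$, not above $B_0$, at which regularity fails only in the
following way.

At $s_1$, the curve $\Gamma$ is geometrically integral with one node, not on $Z$.

At $s_2$, the section $t$ has one double zero on $\Gamma$.

At $s_3$, the form $f$ has one double root.
\end{prop}

\begin{proof}
The variety $\cS^0$ is fibred over the space of regular pairs, with connected
fibres $\Gamma\setminus Z$. So it is enough to find suitable elements in the
topological monodromy over that space, after embedding $k$ in $\mathbb C$.

First fix general $f,h_1,\dots,h_{\nu-1}$, and put
$Y=W_f\cap h_1\cap\dots\cap h_{\nu-1}$. By the theorems of Bertini and Lefschetz,
$Y$ is a smooth connected surface with $H^1(Y,\Z/2)=0$, and $Z_Y=Z\cap Y$ is a
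smooth connected curve.

Let $z\in Z_Y$. The members of $|H_\nu|$ which are singular at $z$ give a very
ample system on the blow-up of $z$. A general one therefore cuts out an integral
curve $\Gamma_0\subset Y$ with a node at $z$, whose branches are transverse to
$Z_Y$, and which elsewhere is smooth and transverse to $Z_Y$. Move $\Gamma_0$ in a
general pencil. In suitable coordinates near $z$, the nearby members are
$\xi\eta=\epsilon^2$. Their vanishing cycle $\delta$ is nonzero in $V$, because
$\Gamma_0$ is irreducible. Two of the $z_i$, say $z_1$ and $z_2$, lie near $z$, and
their coordinates satisfy $\xi\sim\pm\alpha\epsilon$ with $\alpha\neq0$.

Let $\epsilon$ turn once around 0. The monodromy fixes every $z_i$ and acts on $V$
by $\tau_\delta^2=1$. Take a path $\gamma$ from $z_3$ to $z_1$ which enters the
neighbourhood of $z$ only once, along the $\xi$-axis. Since $\xi(z_1)$ turns once
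around 0, the path becomes $\gamma\pm\delta$. So the half
$\frac12\int_\gamma$ of $z_1-z_3$ is moved. This proves (M3), and $V\neq0$.

The dual varieties of $Y$ and $Z_Y$ are distinct irreducible hypersurfaces in
$|H_\nu|$. In a general pencil, each member which is not regular is thus either
nodal and transverse to $Z_Y$, or smooth and simply tangent to $Z_Y$ at one point.
Around a member of the second kind, the monodromy is a transposition of the $z_i$
and is trivial on $V$. These transpositions generate $S_b$, since $Z_Y$ is
connected. Hence $G$ contains the factor $S_b$.

Around the nodal members the monodromy acts on $V$ by transvections. By Lefschetz
theory \cite{La}, the vanishing cycles span the kernel of
$H_1(\Gamma,\Z/2)\to H_1(Y,\Z/2)=0$, and they are conjugate under the group which
these transvections generate. A nonzero submodule of $V$ is not orthogonal to all
of them. So it contains one of them, and then all. This proves (M2). It also shows
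that the vanishing cycles are nonzero, so the nodal members are irreducible.

Finally, let $f$ be a member with a double root of the pencil in (H1). By
Proposition \ref{geom}(ii), for general $h$ the curve $\Gamma$ is smooth and $t$ has
simple zeros on it. A small loop around $f$, with $h$ fixed, transposes two roots
and acts trivially on $V$ and on the $z_i$. Since $G$ maps onto $S_{2m}$, the
conjugates of this element generate the factor $S_{2m}$. This proves (M1).

The three degenerations just used occur over $\bar k$. Choosing a point
$y\in\Gamma\setminus Z$ on each gives $s_1,s_2,s_3$.
\end{proof}

For an even integer $N\geq4$, let $E_N$ be the $\F_2[S_N]$-module of even subsets
of $\{1,\dots,N\}$ modulo complementation. It is simple, with endomorphism ring
$\F_2$. The group $H^1(S_N,E_N)$ has order 2 and is generated by the torsor of odd
subsets modulo complementation. For $N\geq6$ see \cite[Lemma 8.2, Prop.\ 8.4]{Mo2};
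for $N=4$ use inflation and restriction for the Klein subgroup. A permutation with
$c$ cycles, one of them of length 1, fixes a subspace of $E_N$ of dimension $c-2$.

We need similar facts for $V$.

\begin{lem}\label{group}
Assume (M1) and (M2).

(i) The endomorphism ring of the $G_0$-module $V$ is $\F_2$.

(ii) There are elements of $G_0$ with fixed space of dimension 0, and of
dimension 1.

(iii) If the cocycle $\beta:G\to V$ is not a coboundary, there is $g\in G_0$ with
$\beta(g)\notin(g-1)V$.
\end{lem}

\begin{proof}
Let $\Delta$ be the set of $\delta$ with $\tau_\delta\in G_V$. It spans $V$. An
endomorphism commuting with $\tau_\delta$ sends $\delta$ to 0 or to $\delta$, which
gives (i). A product of transvections along linearly independent vectors fixes
exactly the orthogonal of these vectors, which gives (ii).

For (iii), suppose that every element of $G_0$ has a fixed point for the affine
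action $x\mapsto gx+\beta(g)$. Then $\tau_\delta$ acts by
$x\mapsto x+(\langle x,\delta\rangle+a(\delta))\delta$ with $a(\delta)\in\F_2$.
After a change of origin, $a$ vanishes on a basis of $V$ contained in $\Delta$.
Write any other $\delta\in\Delta$ as a sum $\delta_1+\dots+\delta_{N-1}$ of distinct
basis vectors, and put $\delta_N=\delta$.

Let $x$ be a fixed point of $\tau_{\delta_N}\cdots\tau_{\delta_1}$ for the affine
action. The $j$-th factor adds $c_j\delta_j$, where
$$c_j=\langle x,\delta_j\rangle+a(\delta_j)
+\sum_{i<j}c_i\langle\delta_i,\delta_j\rangle .$$
Since $\sum c_j\delta_j=0$, all the $c_j$ have the same value $c$. Summing over $j$
and using $q(\delta_j)=1$, we get
$$a(\delta)=c\Big(N+\sum_{i<j}\langle\delta_i,\delta_j\rangle\Big)
=c\,q(\delta_1+\dots+\delta_N)=0 .$$
So $\beta$ is a coboundary on $G_0$. As $G_0$ is normal in $G$ and $V^{G_0}=0$, it
is a coboundary on $G$.
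\end{proof}

\section{Their quadratic twists}

In this section we fix a point of $\cS^0(k)$ with large monodromy.

Let $\pi:D\to\Gamma$ be the cover, $\iota$ its involution, and $\tilde z_i$ the
point above $z_i$. We recall some facts from \cite{Mu2}. Since $\pi$ is ramified,
$\pi^*:J_\Gamma\to J_D$ is injective and the kernel $A$ of the norm is connected.
The dual of $A$ is $A^\vee=J_D/\pi^*J_\Gamma$. The natural map
$\lambda:A\to A^\vee$ and the map $\mu:A^\vee\to A$ induced by $1-\iota$ are
polarizations, with $\mu\lambda=2$ and $\lambda\mu=2$. The kernel of $\lambda$ is
$\pi^*V$. The kernel of $\mu$ is the module $E_b$ of even sums of the
$\tilde z_i$. We thus have three polarizations $\varphi_j:A_j\to A_j^\vee$, whose
kernels $M_j$ are simple nontrivial Galois modules:
$$\begin{array}{c|ccc}
j&1&2&3\\ \hline
A_j&A&A^\vee&J_C\\
\varphi_j&\lambda&\mu&2\\
M_j&V&E_b&E_{2m}
\end{array}$$

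Let $K''/K'$ be generated by the 4-torsion of the $A_j$. Say that an odd prime of
$k$ is {\em of type $i$} if it splits completely in $K''$, each $A_j$ has
semistable reduction there with toric rank at most 1, and the isogeny induced by
$\varphi_j$ on toric parts has degree 2 for $j=i$ and degree 1 for $j\neq i$.

\begin{thm}\label{twist}
Suppose that $C$ has a zero-cycle of degree 1 over every completion of $k$, and
that there is a prime $\fp_i$ of type $i$ for $i=1,2,3$. Suppose that the
Jacobians of all the twists $C^d$ and $D^d$ have Tate--Shafarevich groups with
finite 2-primary part. Then there is $d\in k^*$ such that $C^d$ and $D^d$ both have
a zero-cycle of degree 1.
\end{thm}

The quadratic twists $A_j^d$ inherit the polarizations $\varphi_j$, with the same
kernels $M_j$. Let $L_{j,v}(d)\subset H^1(k_v,M_j)$ be the image of the Kummer map
of $\varphi_j$ for this twist. Let $\Sel_j(d)\subset H^1(k,M_j)$ be the Selmer
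group defined by these local conditions. It is finite and maps onto
$\Sha(A_j^d)[\varphi_j]$. The proof of the theorem needs three lemmas.

\begin{lem}\label{parity}
Each $L_{j,v}(d)$ is its own orthogonal for local duality, and
$$\dim\Sel_j(d)-\dim\Sel_j(d')\equiv\sum_v\dim
\frac{L_{j,v}(d)}{L_{j,v}(d)\cap L_{j,v}(d')}\pmod 2 .$$
Moreover, on each twist, $\varphi_j$ comes from a line bundle defined over $k$.
\end{lem}

\begin{proof}
The symmetric line bundles inducing $\varphi_j$ correspond, Galois equivariantly, to
the quadratic refinements of the pairing $e_2(x,\varphi_jy)$ on $A_j[2]$
(\cite[\S3.4]{PR1}). For $j=3$ this pairing is zero. For $j=1$ and $j=2$ it comes
from a nondegenerate invariant pairing on $A_j[2]/M_j$, which is $E_b$ and $V$
respectively. Such a pairing is unique, since these modules have endomorphism ring
$\F_2$. On $E_b$ it is refined by $I\mapsto|I|/2$, as 4 divides $b$. On $V$ it is
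refined by $q$. So $\varphi_j$ comes from a symmetric line bundle over $k$.

The involution $-1$ lifts to this bundle, so we can twist it. The resulting
automorphism of the theta group is trivial on $\Gm$ and on $M_j$. It is therefore
given by a Galois invariant character of $M_j$, which must be trivial. Thus all the
twists have the same theta group.

By \cite[\S4]{PR2}, the connecting maps of the theta group are quadratic maps
$Q_v:H^1(k_v,M_j)\to\Q/\Z$ whose bilinear forms are the local duality pairings. The
Kummer images are their own orthogonals and $Q_v$ vanishes on them. The sum
$\sum Q_v$ vanishes on global classes.

Write $L_v,L'_v$ for the two local conditions, and put
$${\mathcal E}=\bigoplus_v\,(L_v+L'_v)/(L_v\cap L'_v)=L\oplus L' .$$
The form $\sum Q_v$ vanishes on $L$ and $L'$, and makes $\mathcal E$ a hyperbolic
quadratic space over $\F_2$. Let $E\subset\mathcal E$ be the image of the global
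classes which lie in $L_v+L'_v$ for all $v$. By Poitou--Tate duality, $E$ is maximal
isotropic. The difference of the Selmer dimensions is
$\dim(E\cap L)-\dim(E\cap L')$. Since the maximal isotropic subspaces fall into two
families, this is congruent to $\dim L$ modulo 2.
\end{proof}

\begin{lem}\label{local}
(i) Let $\fq$ be an odd prime of good reduction for $A$ and $J_C$, with Frobenius
$\sigma$. If $d$ has even valuation at $\fq$, then $L_{j,\fq}(d)$ is the unramified
subgroup $H^1_{nr}\simeq M_j/(\sigma-1)M_j$. If $M_j^\sigma=0$, then
$H^1(k_\fq,M_j)=0$.

(ii) Suppose instead that $d$ has odd valuation at $\fq$. If $\sigma$ is trivial on
$K''$, or if $M_i^\sigma=0$ for $i\neq j$, then $L_{j,\fq}(d)\cap H^1_{nr}=0$.

(iii) Let $\fp$ be of type $i$ and let $d$ be a nonsquare unit at $\fp$. Then
$L_{j,\fp}(1)\cap L_{j,\fp}(d)$ has codimension 1 in $L_{j,\fp}(1)$ if $j=i$, and
codimension 0 otherwise.
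\end{lem}

\begin{proof}
Part (i) is standard. At such a prime every $L_{j,\fq}(d)$ has dimension
$\dim M_j^\sigma$.

For (ii), let $\psi$ be the isogeny with $\psi\varphi_j=2$. There is an exact
sequence
$$0\to\ker\psi\to A_j^\vee[2]\buildrel\psi\over\to M_j\to0,$$
where $\ker\psi$ is $M_2$, $M_1$, 0 for $j=1,2,3$. Under either hypothesis, $\psi$
is surjective on $\sigma$-invariants. A generator of inertia acts by $-1$ on
$A_j^d[4]$. So the Kummer class of $a\in A_j^\vee[2]^\sigma$ takes the value
$\psi(a)$ on it. Restriction to inertia thus maps $L_{j,\fq}(d)$ onto $M_j^\sigma$,
and it is injective by dimension.

For (iii), the 2-primary torsion of $(A_j^\vee)^d(k_\fp)$ is killed by 2, since
Frobenius acts by $-1$ on the 4-torsion. These points generate the cokernel of
$\varphi_j$, and their preimages are unramified. So $L_{j,\fp}(d)\subset H^1_{nr}$,
with equality by dimension.

It remains to compute the image of $L_{j,\fp}(1)$ in $H^1(k_\fp^{nr},M_j)$. This is
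the image of $A_j^\vee(k_\fp)$ in
$$A_j^\vee(k_\fp^{nr})/\varphi_jA_j(k_\fp^{nr})=\Phi'/\varphi_j\Phi,$$
where $\Phi,\Phi'$ are the component groups of the N\'eron models of
$A_j,A_j^\vee$. It is zero in the case of good reduction.

Suppose that the toric rank is 1. The tori are split, because their 4-torsion and
$\mu_4$ are constant. The component group is functorially a quotient of the
cocharacter group of the torus (\cite[IX, 11.5]{SGA7}). So $\Phi'$ is cyclic and
constant, and $A_j^\vee(k_\fp)$ maps onto it. Its order is even, since the identity
component contains only half of the 2-torsion points. Hence $\Phi'/\varphi_j\Phi$
has order 2 or 1 according as $\varphi_j$ has degree 2 or 1 on the tori.
\end{proof}

Write $\Gal_E$ for the absolute Galois group of a field $E$. Choose
$e_i\in J_\Gamma(\bar k)$ with $2e_i=o-z_i$. For $\sigma$ fixing $z_i$, put
$\kappa_i(\sigma)=\sigma e_i-e_i\in V$.

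\begin{lem}\label{kummer}
Let $R/k$ be a finite abelian extension. Then $\kappa_1:\Gal_{KR}\to V$ is
surjective. If $\beta\in H^1(k,M_j)$ has nonzero restriction to $K$, then
$\beta:\Gal_{KR}\to M_j$ is surjective. If moreover $j=1$, so is
$(\beta,\kappa_1):\Gal_{KR}\to V\times V$.
\end{lem}

\begin{proof}
On $\Gal_K$, the maps $\beta$ and $\kappa_1$ are homomorphisms. The first is
equivariant for conjugation by $\Gal_k$. The second is equivariant for the
stabilizer of $z_1$, which maps onto $G_V$ by (M1).

If $\kappa_1$ were equivariant for $\Gal_k$, all the $\kappa_i$ would agree on
$\Gal_K$, contrary to (M3). So $\kappa_1$ is nonzero on $\Gal_K$, and so is
$\beta+\kappa_1$ when $j=1$.

A nonzero equivariant homomorphism from $\Gal_K$ to a simple nontrivial module is
surjective on $\Gal_{KR}$, because conjugation acts trivially on $\Gal(KR/K)$. This
applies to $\beta$, $\kappa_1$ and $\beta+\kappa_1$. By Lemma \ref{group}(i), a
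proper submodule of $V\times V$ lies in $V\times0$, in $0\times V$ or in the
diagonal. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twist}]
Let $P^d\subset\Pic^1(D^d)$ be the fibre of the norm above $o$. It is a torsor under
$A^d$. The fixed locus of $\iota$ in $P^d$ is a torsor under $A[2]$ which does not
depend on $d$. It contains the points $\tilde z_i+\pi^*e_i$. Its image under
$\lambda$ is the torsor of odd subsets of $\{z_1,\dots,z_b\}$; let
$\theta_2\in H^1(G,M_2)$ be its class. Similarly, $\Pic^1(C^d)$ is induced from the
torsor of odd subsets of the roots of $f$, with class $\theta_3\in H^1(G,M_3)$. Put
$\theta_1=0$. For $j=2,3$, restriction from $G$ to the relevant symmetric group is
injective on $H^1$, so $H^1(G,M_j)=\langle\theta_j\rangle$.

Let $S$ be a finite set of places containing the archimedean places, the places
above 2, the $\fp_i$, the primes ramified in $K''$, and the primes of bad reduction
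of $C\to\bP^1$ and $D\to\Gamma$. Let $\Omega\subset\Gal_k$ be the set of elements
which fix a root of $f$ and, for some $i$, both $z_i$ and a half of $o-z_i$. Call
$d$ {\em admissible} if:
\begin{itemize}
\item $d$ has even valuation at the $\fp_i$ and is a square at the other places
of $S$;
\item every prime outside $S$ where $d$ has odd valuation has its Frobenius in
$\Omega$.
\end{itemize}

For admissible $d$, over every completion, $C^d$ and $D^d$ have zero-cycles of
degree 1 and $P^d$ has a point. Where $d$ is a square, this follows from the
hypothesis on $C$ and the rational point of $D$ above $o$. At the $\fp_i$ and at the
primes of odd valuation, use the ramification points and a point
$\tilde z_i+\pi^*e$ with $2e=o-z_i$. Everywhere else there is good reduction. In
particular $\theta_j\in\Sel_j(d)$.

We shall find an admissible $d$ such that
\begin{equation}\label{goal}
\Sel_j(d)=\langle\theta_j\rangle\qquad(j=1,2,3).
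\end{equation}
We start with $d=1$ and repeatedly replace $d$ by $d\varepsilon$. At each stage,
let $\Sigma\supset S$ be a finite set containing the primes dividing $d$, such that
the ring $O_\Sigma$ of $\Sigma$-integers is principal. Let $R$ be generated over $k$
by the square roots of the elements of $O_\Sigma^*$. The id\`ele class group is
$\big(\prod_{v\in\Sigma}k_v^*\times\prod_{v\notin\Sigma}O_v^*\big)/O_\Sigma^*$, so
class field theory provides two kinds of $\varepsilon\in k^*$.

\smallskip

(a) Suppose that two distinct primes $\fq,\fq'\notin\Sigma$ have the same Frobenius
in $R/k$. There is $\varepsilon$ which is a square at the places of $\Sigma$ and has
odd valuation exactly at $\fq$ and $\fq'$.

(b) Suppose that the Frobenius of $\fq\notin\Sigma$ in $R/k$ generates the inertia
group of $\fp_i$. There is $\varepsilon$ which is a nonsquare unit at $\fp_i$, is a
square at the other places of $\Sigma$, and has odd valuation exactly at $\fq$.

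\smallskip

The primes used below exist by Chebotarev's theorem.

\medskip

{\em Step 1: removing the classes which vanish on $K$.}
Let $0\neq\beta\in H^1(G,V)$, and take $g$ as in Lemma \ref{group}(iii). Choose
$\sigma\in\Gal_k$ acting as $g$ on $V$, as a $(b-1)$-cycle fixing $z_1$ on the $z_i$,
and as a $(2m-1)$-cycle on the roots. These cycles have odd order and act trivially
on $V$, so $\beta(\sigma)=\beta(g)$. By Lemma \ref{kummer} we may arrange
$\kappa_1(\sigma)=0$, and then $\sigma\in\Omega$.

Apply (a) to two primes with Frobenius $\sigma$ in $K'R/k$. The class $\beta$ is
unramified and nonzero at $\fq$. By Lemma \ref{local}(ii), it does not satisfy the
new local condition at $\fq$. Later steps do not change this condition. Doing this
for each $\beta$, we have from now on
\begin{equation}\label{inflated}
\Sel_j(d)\cap H^1(G,M_j)=\langle\theta_j\rangle\qquad(j=1,2,3).
\end{equation}

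{\em Step 2: parity.}
The prime $\fp_i$ splits in $K''$. So we can apply (b) with a prime $\fq$ which
splits completely in $K''$. In Lemma \ref{parity}, the prime $\fq$ contributes
$\dim M_j$, which is even. By Lemma \ref{local}(iii), the prime $\fp_i$ contributes 1
if $j=i$ and 0 otherwise. No other place contributes. We can therefore change the
three parities independently. We make each $\dim\Sel_j(d)/\langle\theta_j\rangle$
even.

\medskip

{\em Step 3: lowering the dimension.}
Suppose that $\dim\Sel_j(d)/\langle\theta_j\rangle\geq2$. By (M1),
Lemma \ref{group}(ii) and the formula for fixed spaces in $E_N$, there is
$\sigma_0\in\Gal_k$ which fixes $z_1$ and a root of $f$, and satisfies
$$\dim M_j^{\sigma_0}=1,\qquad M_i^{\sigma_0}=0\quad(i\neq j).$$

Let $\beta\in\Sel_j(d)\setminus\langle\theta_j\rangle$. By (\ref{inflated}) and
Lemma \ref{kummer}, there is $\sigma\in\Gal_{KR}\,\sigma_0$ with
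$\beta(\sigma)\notin(\sigma-1)M_j$, and with $\kappa_1(\sigma)=0$ if $j=1$. If
$j\neq1$, then $\sigma-1$ is invertible on $V$, so $\sigma$ fixes a half of $o-z_1$
automatically. In all cases $\sigma\in\Omega$. We obtain a prime $\fq\notin\Sigma$
with Frobenius in $\Omega$, equal to $\sigma_0$ on $KR$, at which $\beta$ is nonzero.
The class $\theta_j$ vanishes at $\fq$.

Some $\beta'\in\Sel_j(d)\setminus\langle\theta_j\rangle$ vanishes at $\fq$. Choose
$\fq'$ for $\beta'$ in the same way, with the same $\sigma_0$, and apply (a). The map
$$\Sel_j(d)\to H^1_{nr}(k_\fq,M_j)\oplus H^1_{nr}(k_{\fq'},M_j)\simeq\F_2^2$$
is surjective, and its kernel is contained in $\Sel_j(d\varepsilon)$.

Conversely, by reciprocity, a class in $\Sel_j(d\varepsilon)$ is orthogonal to the
image of this map. So it is unramified at $\fq$ and $\fq'$, and it vanishes there by
Lemma \ref{local}(ii). Hence $\Sel_j(d\varepsilon)$ is the kernel, and the dimension
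has dropped by 2. The other two Selmer groups are unchanged, by
Lemma \ref{local}(i). After finitely many steps we reach (\ref{goal}).

\medskip

{\em Step 4: the Cassels--Tate pairing.}
By (\ref{goal}), the group $\Sha(J_C^d)[2]$ has order at most 2. If a curve has a
divisor of degree 1 over every completion and the 2-primary part of $\Sha$ of its
Jacobian is finite, then $\Sha[2]$ has even dimension
(\cite[Thm.\ 8, Cor.\ 12]{PS}). So $\Sha(J_C^d)[2]=0$, and $\Pic^1(C^d)$ has a
$k$-point.

Since $A^d$ is an isogeny factor of the Jacobian of $D^d$, the 2-primary parts of
$\Sha(A^d)$ and $\Sha((A^\vee)^d)$ are finite. They are dual to each other. Since
$\Sel_1(d)=0$, the map $\lambda$ between them is injective, hence bijective. The
pairing which it defines on the first group is therefore nondegenerate. It is
alternating by Tate's theorem (see \cite{PS}), because $\lambda$ comes from a line
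bundle over $k$. So $\Sha(A^d)[2]$ has even dimension.

But $\lambda$ embeds $\Sha(A^d)[2]$ in $\Sha((A^\vee)^d)[\mu]$, which has order at
most 2 by (\ref{goal}). Thus $\Sha(A^d)[2]=0$, and $P^d\subset\Pic^1(D^d)$ has a
$k$-point.

The obstruction to representing a $k$-point of $\Pic^1$ by a divisor over $k$ lies
in the Brauer group of $k$. For both curves it vanishes at every place, since they
have local zero-cycles of degree 1. So it vanishes.
\end{proof}

\section{Existence of zero-cycles of degree 1}

We use freely that a smooth variety has a zero-cycle of a given degree if and only
if a dense open subset has one.

\begin{thm}\label{main}
Let $k$ be a number field and let $X\to B$ be as in Section 2. Assume that:

(i) there is $y_0\in U(k)$ such that the curve $X_{y_0}$ has a zero-cycle of
degree 1 over every completion of $k$;

(ii) the Jacobians of curves over extensions of $k$ of odd degree have
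Tate--Shafarevich groups with finite 2-primary part.

\noindent Then $X_U$, and hence every smooth projective model of $X$, has a
zero-cycle of degree 1.
\end{thm}

\begin{proof}
We look for a closed point of $\cS^0$ of odd degree to which Theorem \ref{twist}
applies.

The field $K'$ attached to the generic point of $\cS$ defines a connected Galois
\'etale cover $\cS'\to\cS^0$. By Proposition \ref{mono}, a closed point whose fibre
in $\cS'$ is integral has large monodromy. There is such a point $s_*$, by Hilbert's
irreducibility theorem applied to a generically finite map from $\cS$ to a projective
space. Choose also $s_0\in\cS(k)$ above $y_0$.

By Proposition \ref{geom}(i) and Bertini's theorem, there is a smooth, projective,
geometrically connected curve $T\subset\cS$ which contains $s_0,s_*,s_1,s_2,s_3$ and
avoids the inverse image of $B_0$. Since $T$ contains $s_*$, the inverse image $T'$
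of $T$ in $\cS'$ is integral. Trivialize $\cL$ on an open subset of $T$ containing
the five points, and let $T^0$ be the intersection of this subset with $\cS^0$. We
now describe three local conditions on a point $s$ of $T^0$.

\medskip

All fibres of $X\times_BT\to T$ are geometrically integral. This remains true on a
model of $T$ outside a finite set $S_0$ of places, which we take to contain the
archimedean ones. Let $v\notin S_0$, let $E/k_v$ be finite and let $s\in T^0(E)$. By
the Weil estimates and Hensel's lemma, the curve $C_s$ has a zero-cycle of degree 1
over $E$.

Let $v\in S_0$ and let $E/k_v$ be finite. By (i), the curve $X_{y_0}$ has a point
over an extension of $E$ of odd degree. By the implicit function theorem, so does
$C_s$ for all $s\in T^0(E)$ close to $s_0$. Being a double cover of $\bP^1$, it then
has a zero-cycle of degree 1.

\medskip

Next we construct the primes of type $i$. Let $T''\to T^0$ be a connected finite
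\'etale cover which splits $\cS'$ and the 4-torsion of the $A_j$. On its smooth
compactification take a point $s_i''$ above $s_i$. Choose distinct large primes
$\fp_i\notin S_0$, with $\fp_i$ split completely in $k(s_i'')$. Take a
$k_{\fp_i}$-point of $T''$ close to $s_i''$, and let $s_i'\in T^0(k_{\fp_i})$ be its
image. At $s_i'$ the points which generate $K''$ are all rational. The curves
$C,\Gamma,D$ at $s_i'$ have models whose special fibres degenerate exactly as they do
at $s_i$. In particular their Jacobians are semistable.

For $i=1$, the reduction of $C$ is smooth and that of $\Gamma$ has one node. The
reduction of $D$ is integral, with two nodes exchanged by $\iota$. The torus of $J_D$
is geometrically $\Gm^2$. The torus of $\pi^*J_\Gamma$ is the diagonal and that of
$A$ is the antidiagonal. They meet in $\mu_2$. So $\lambda$ has degree 2 on the tori,
and $\mu$ has degree 1.

For $i=2$, the reductions of $C$ and $\Gamma$ are smooth, and that of $D$ is integral
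with one node. The torus of $J_D$ has dimension 1 and lies in $A$. It is the kernel
of pull-back to the normalization. The normalization is still ramified over $\Gamma$,
so the torus meets $\pi^*J_\Gamma$ trivially. So $\lambda$ has degree 1 on the tori,
and $\mu$ has degree 2.

For $i=3$, the variety $A$ has good reduction and $J_C$ has toric rank 1.

In each case the conditions defining type $i$ hold at $s_i'$. They also hold at all
nearby points of $T^0(k_{\fp_i})$.

\medskip

We now argue as in \cite{CT08}. Let $N\geq3$ be an odd integer such that the divisor
$Ns_0$ on $T$ is very ample. The incidence variety $I\subset T\times|Ns_0|$ is a
projective bundle over $T$, and is finite of degree $N$ over $|Ns_0|$. In particular
$I\times_TT'$ is integral. For each $i$, choose a reduced member of $|Ns_0|$ over
$k_{\fp_i}$ which contains $s_i'$.

Hilbert subsets of a projective space over $k$ satisfy weak approximation
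(\cite{Ek}). So there is a member of $|Ns_0|$ over $k$ with the following
properties. It consists of one closed point $s\in T^0$ of degree $N$, whose fibre in
$T'$ is integral. It is as close as we wish to $Ns_0$ at the places of $S_0$, and to
the chosen divisors at the $\fp_i$.

Put $k'=k(s)$. The point $s$ has large monodromy. Since a completion of $k$ has only
finitely many extensions of degree at most $N$, we can ensure that $C_s$ has a
zero-cycle of degree 1 over every completion of $k'$. The field $k'$ has a prime of
degree 1 above $\fp_i$ at which $s$ is close to $s_i'$, and this prime is of type $i$.

Theorem \ref{twist} over $k'$ gives $d$ such that $C^d\times D^d$ has a zero-cycle of
degree 1 over $k'$. By (\ref{diagram}), $X_U$ has a zero-cycle of odd degree $N$ over
$k$. The fibre $X_{y_0}$ carries one of degree 2.
\end{proof}

\begin{cor}\label{hasse}
Let $B=\bP^n$ with $n\geq r+2$. Assume (H1), (H2) and hypothesis (ii) of
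Theorem \ref{main}. If a smooth projective model of $X$ has a zero-cycle of degree 1
over every completion of $k$, then it has one over $k$.
\end{cor}

The statement in the introduction is the case $r=2m$.

\begin{proof}
The variety $X_U$ has a zero-cycle of degree 2, so we may replace $k$ by an extension
of odd degree. It has $k_v$-points for almost all $v$. At each remaining place it has
a point over an extension $E_v/k_v$ of odd degree. By Krasner's lemma there is an
extension of $k$ of odd degree whose completions above each such $v$ are all
isomorphic to $E_v$. We may thus assume that $X_U$ has points in all completions.

Take $y_1\in U(k)$. The fibre $X_{y_1}$ has $k_v$-points for $v$ outside a finite set
$S_1$. By weak approximation, choose $y_2\in U(k)$ such that $X_{y_2}$ has
$k_v$-points for $v\in S_1$ and the line through $y_1$ and $y_2$ misses $B_0$. This is
possible by Proposition \ref{geom}(i).

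The fibres above this line are geometrically integral. So, for $v$ outside a finite
set $S_2\supset S_1$, every smooth fibre above a $k_v$-point of the line has a
$k_v$-point. Choose $y_0\in U(k)$ on the line, close to $y_2$ at the places of $S_1$
and to $y_1$ at those of $S_2\setminus S_1$. Then $X_{y_0}$ has points in all
completions, and Theorem \ref{main} applies.
\end{proof}

\begin{rmq}
Take $B=\bP^n$, $\cL=O(l)$ and $r=2m$. For general $F$ the variety $X$ is smooth, and
it is simply connected by the Lefschetz theorem. Its canonical bundle is the pull-back
of $O(m-2,l-n-1)$. For $l\geq2$ the K\"unneth formula gives
$H^1(\bP^1\times\bP^n,T(-m,-l))=0$, where $T$ is the tangent bundle. So every small
deformation of $X$ is again such a double cover. This justifies the description given
in the introduction. The index of $X$ can be 2, for instance when $F$ is negative
definite at a real place.
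\end{rmq}

\begin{rmq}
The complete families of general type obtained here have dimension at least 9. Smaller
linear systems give examples of lower dimension. With $r=1$, Corollary \ref{hasse}
applies to the fourfolds $w^2=f_0(x)g_0(y)+f_1(x)g_1(y)$ over $\bP^1\times\bP^3$, for
every $m\geq2$ and $l\geq1$.
\end{rmq}

\begin{rmq}
The proof gives no control of the local classes of the zero-cycle, so it does not
reach the finer conjecture of \cite{CT99} on the image of
$CH_0(X)\to\prod_vCH_0(X_{k_v})$. It also needs $D\to\Gamma$ to be ramified. It
therefore does not apply to bielliptic surfaces, where the twisting cover is
\'etale.
\end{rmq}

\begin{thebibliography}{99}

\bibitem{CT99} J.-L. Colliot-Th\'el\`ene, Conjectures de type local-global sur
l'image des groupes de Chow dans la cohomologie \'etale, Proc. Sympos. Pure Math.
67 (1999).

\bibitem{CT08} J.-L. Colliot-Th\'el\`ene, Remarques sur un article r\'ecent de
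B. Poonen, arXiv preprint, September 2008.

\bibitem{CTSS} J.-L. Colliot-Th\'el\`ene, F. Scavia and A. N. Skorobogatov,
Zero-cycles on surfaces dominated by products of hyperelliptic curves,
arXiv:2607.18906.

\bibitem{Ek} T. Ekedahl, An effective version of Hilbert's irreducibility theorem,
S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math. 91 (1990).

\bibitem{SGA7} A. Grothendieck, Groupes de monodromie en g\'eom\'etrie alg\'ebrique
(SGA 7 I), Lecture Notes in Math. 288 (1972).

\bibitem{HS} Y. Harpaz and A. N. Skorobogatov, Hasse principle for Kummer varieties,
Algebra Number Theory 10 (2016).

\bibitem{HW} Y. Harpaz and O. Wittenberg, On the fibration method for zero-cycles and
rational points, Ann. of Math. 183 (2016).

\bibitem{KMR} Z. Klagsbrun, B. Mazur and K. Rubin, Disparity in Selmer ranks of
quadratic twists of elliptic curves, Ann. of Math. 178 (2013).

\bibitem{La} K. Lamotke, The topology of complex projective varieties after
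S. Lefschetz, Topology 20 (1981).

\bibitem{MR} B. Mazur and K. Rubin, Ranks of twists of elliptic curves and Hilbert's
tenth problem, Invent. Math. 181 (2010).

\bibitem{Mo1} A. Morgan, Quadratic twists of abelian varieties and disparity in
Selmer ranks, Algebra Number Theory 13 (2019).

\bibitem{Mo2} A. Morgan, Hasse principle for Kummer varieties in the case of generic
2-torsion, arXiv:2309.02374.

\bibitem{Mu1} D. Mumford, Theta characteristics of an algebraic curve, Ann. Sci.
\'Ecole Norm. Sup. 4 (1971).

\bibitem{Mu2} D. Mumford, Prym varieties I, in Contributions to Analysis, Academic
Press (1974).

\bibitem{Po} B. Poonen, Insufficiency of the Brauer--Manin obstruction applied to
\'etale covers, Ann. of Math. 171 (2010).

\bibitem{PR1} B. Poonen and E. Rains, Self cup products and the theta characteristic
torsor, Math. Res. Lett. 18 (2011).

\bibitem{PR2} B. Poonen and E. Rains, Random maximal isotropic subspaces and Selmer
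groups, J. Amer. Math. Soc. 25 (2012).

\bibitem{PS} B. Poonen and M. Stoll, The Cassels--Tate pairing on polarized abelian
varieties, Ann. of Math. 150 (1999).

\bibitem{Sa} S. Saito, Some observations on motivic cohomology of arithmetic schemes,
Invent. Math. 98 (1989).

\bibitem{SSD} A. N. Skorobogatov and P. Swinnerton-Dyer, 2-descent on elliptic curves
and rational points on certain Kummer surfaces, Adv. Math. 198 (2005).

\bibitem{Wi} O. Wittenberg, Z\'ero-cycles sur les fibrations au-dessus d'une courbe
de genre quelconque, Duke Math. J. 161 (2012).

\end{thebibliography}
\end{document}
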